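\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\Gm{\mathbb G_m}
\def\Xscr{\mathcal X}
\def\Zscr{\mathcal Z}
\def\st{\mathrm{st}}
\def\id{\mathrm{id}}
\def\r{\rightarrow}
\newcommand{\la}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\coh}{coh}
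\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}

\title[Summands of non-commutative crepant resolutions]{On the number of summands of a non-commutative crepant resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
The number of simple modules of a non-commutative crepant resolution is expected to be the stringy Euler number of the singularity. We prove this for quasi-homogeneous isolated Gorenstein singularities of any dimension. It follows that several classical cones have no such resolution. We first put a grading on the resolution, and then apply a new constraint on the graded Euler form of a smooth and proper DG-algebra.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We work over $\CC$. Here are two families of isolated Gorenstein singularities.
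\begin{example}\label{ex1}
Let $2\le p\le m-2$ and let $R$ be the homogeneous coordinate ring of the Grassmannian of $p$-planes in $\CC^m$ for the Pl\"ucker embedding.
\end{example}
\begin{example}\label{ex2}
Let $R$ be the coordinate ring of the closure of the minimal nilpotent orbit in a simple Lie algebra of type $D_m$ ($m\ge4$), $E_6$, $E_7$ or $E_8$.
\end{example}
A \emph{non-commutative crepant resolution} (NCCR) of a normal Gorenstein domain is the endomorphism ring $\Lambda$ of a non-zero reflexive module such that $\Lambda$ is maximal Cohen-Macaulay and has finite global dimension \cite{VdB1}. In Example \ref{ex1} an NCCR exists if $p$ and $m$ are coprime \cite{SV,Doyle}. Proving that a ring has no NCCR is a different matter, since modules of arbitrary rank must be excluded. Dao's method \cite{Dao} does this for many complete intersections, but apart from one quadric the rings above are not of that kind.

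A resolution of a complete local ring has a basic numerical invariant, the number $n(\Lambda)$ of its simple modules. This is also the number of non-isomorphic indecomposable summands of the defining module. It is expected to equal Batyrev's stringy Euler number $e_{\st}$ \cite{Batyrev}; see De Deyn \cite{DD}, who compares the two in the coprime case of Example \ref{ex1}, and the survey \cite{VdB2}. This is a non-commutative form of the numerical McKay correspondence. In dimension at most three it follows from the derived equivalence between $\Lambda$ and a crepant resolution \cite{VdB1}. In higher dimension there may be no crepant resolution to compare with, and to our knowledge it was not even known that $n(\Lambda)$ is independent of $\Lambda$.

\medskip

We prove the expected formula for all quasi-homogeneous isolated singularities.
\begin{theorem}\label{main} \textup{(see \S\ref{sec:proofmain})}
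Let $R=\CC+R_1+R_2+\cdots$ be a finitely generated graded Gorenstein domain of dimension $d\ge3$ with an isolated singularity and Gorenstein parameter $a$. Let $U$ be the complement of the vertex in $\Spec R$. If $\Lambda$ is any NCCR of the completion $\widehat R$, then $a>0$ and
\[
n(\Lambda)=e_{\st}(\Spec R)=\frac1a\sum_{\zeta\in\CC^*}\chi(U^\zeta/\Gm).
\]
In particular $n(\Lambda)=\chi(\Proj R)/a$ if $R$ is generated in degree one.
\end{theorem}
Thus all NCCRs of $\widehat R$ have the same number of simple modules, and this number is the Euler characteristic of a crepant resolution whenever one exists. Since $(d-1)$-cluster tilting modules define NCCRs \cite{Iyama}, every basic $(d-1)$-cluster tilting object of $\underline{\operatorname{MCM}}(\widehat R)$ has $e_{\st}-1$ indecomposable summands. The integrality of $n(\Lambda)$ gives an obstruction to existence.
\begin{corollary}\label{cor} \textup{(see \S\ref{sec:examples})}
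In Example \ref{ex1} there is no NCCR unless $m$ divides $\binom mp$. If $p$ is prime then an NCCR exists if and only if $p\nmid m$. In Example \ref{ex2} there is no NCCR.
\end{corollary}

Our approach is that of Keller, Murfet and Van den Bergh \cite{KMV}. They show that a rigid module over $\widehat R$ is the completion of a graded module, and they study graded modules through sheaves on $\Proj R$. Applied to an NCCR this gives a graded algebra $\Lambda$ and a square matrix $P(t)$ of Laurent polynomials which presents the Grothendieck group of the stack $[U/\Gm]$. Let $N$ be the rank of this group and let $v$ be the order of $\det P(t)$ at $t=0$. Gorenstein duality gives
\[
a\,n(\Lambda)=N+2v.
\]
If $\Lambda$ is non-negatively graded then $v=0$. This is the situation covered by the decompositions of Orlov \cite{Orlov} and Minamoto and Mori \cite{MM}. However the grading supplied by \cite{KMV} is only bounded below, and the difficulty is to show that $v$ vanishes nevertheless.

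We do this by compactifying $\Lambda$ and applying the following result, which is independent of the rest of the paper. The terminology is explained in \S\ref{sec:notation}.
\begin{theorem}\label{euler} \textup{(see \S\ref{sec:proofeuler})}
Let $B$ be a DG-algebra of Tate type with a weight grading. Let $e_1,\dots,e_r$ be closed idempotents of degree and weight zero such that the $Be_i$ form a basis of $K_0(B)_\QQ$. Put
\[
\Gamma_{ij}(z)=\sum_{p,w}(-1)^p\dim H^p(e_iBe_j)_w\,z^w .
\]
Then $\det\Gamma(1)\neq0$, and the derivative of $\det\Gamma(z)$ vanishes at $z=1$.
\end{theorem}
In \S\ref{sec:cartan} we record a consequence for Cartan determinants of finite dimensional algebras.

We do not prove the formula $n(\Lambda)=e_{\st}$ for singularities which are not quasi-homogeneous or not isolated, although Proposition \ref{count} applies in the non-isolated case. Nor do we decide those cases of Example \ref{ex1}, such as $(p,m)=(4,10)$, where $m$ divides $\binom mp$ but $p$ and $m$ are not coprime.

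\section{Acknowledgement}
Besides \cite{KMV}, the proof relies on Efimov's embedding theorem \cite{Efimov}. Lemma \ref{rotate} is a strict version of the symmetry of iterated traces \cite{BN,CP}, and the pairing in Lemma \ref{pairing} is a form of the Mukai pairing \cite{Shklyarov}. Theorem \ref{euler} was suggested by the genus one relation of topological field theory known as the $1/12$-axiom \cite{LS}, and by the Libgober-Wood identity \cite{LW}. Neither is used in the proof.

\section{Notations and conventions}\label{sec:notation}
Differentials are denoted by $\partial$, linear duals by $(-)^*$ and supertraces by $\str$. We suppress the signs dictated by the Koszul rule. A \emph{weight grading} on a DG-algebra is an additional $\ZZ$-grading for which $\partial$ has weight zero. A DG-algebra $B$ is \emph{of Tate type} if $H^*(B)$ is finite dimensional and the diagonal bimodule is obtained by finitely many shifts and cones from bimodules $M\otimes M'$, where $M$ is a perfect left module and $M'$ is a perfect right module. Such an algebra is smooth and proper.

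The Gorenstein parameter of $R$ is defined by $\omega_R\cong R(-a)$. For a noetherian graded ring $\Lambda$ we write $\qgr\Lambda$ for the category of finitely generated graded modules modulo those of finite length. We put $D=\CC[\delta]/(\delta^2)$. If $V$ is a complex or a DG-module and $\iota$ is a closed endomorphism of degree one, then $V_\iota$ is $V\otimes D$ with differential $\partial+\delta\iota$.

\section{The graded Euler form}
\subsection{Some preliminaries on traces}\label{sec:traces}
Let $A$ be a finite dimensional DG-algebra. For DG-bimodules $X,Y$ we put
\[
XY=X\otimes_AY,\qquad \la X=X/[A,X],
\]
and we let $\theta:\la{XY}\r\la{YX}$ be the flip. A \emph{cell bimodule} is a finite iterated cone of shifts of bimodules $Ae\otimes e'A$, where $e,e'$ are closed idempotents of degree zero.

Let $X^\vee$ be the bimodule of left $A$-linear maps $X\r A$, so that $(b\psi c)(x)=\psi(xb)c$. If $X$ is a cell bimodule then $X^\vee$ is built from the bimodules $(e'A)^*\otimes eA$. Hence for cell bimodules $X,Y$ the objects $XY$, $X^\vee$, $YX^\vee$, $X^\vee Y$ and their images under $\la-$ agree with their derived versions.

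If $X_1,X_2$ are finitely generated and projective as graded left modules, then a bimodule map $f:X_1Y_1\r Y_2X_2$ has a \emph{mate}
\[
f^\sharp:Y_1X_2^\vee\longrightarrow X_1^\vee X_1Y_1X_2^\vee\xrightarrow{\ f\ }X_1^\vee Y_2X_2X_2^\vee\longrightarrow X_1^\vee Y_2 ,
\]
defined using coevaluation and evaluation. The operation $f\mapsto f^\sharp$ commutes with differentials and is natural in all four bimodules. For finite dimensional $X,Y$ and a bimodule map $f:XY\r YX$ of degree zero, not necessarily closed, put
\[
\Tr(f)=\str\bigl(\theta\la f:\la{XY}\r\la{XY}\bigr).
\]
\begin{lemmas}\label{rotate}
If $X,Y$ are cell bimodules then $\Tr(f)=\Tr(f^\sharp)$.
\end{lemmas}
\begin{proof}
The statement does not involve the differentials. We may add a summand to $Y$ and assume that it is free. Only the diagonal entries of $f$ with respect to a basis contribute to either side, so we may take $Y=A\otimes A$. Then $f$ is a sum of maps
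\[
X\otimes A\r A\otimes X,\qquad x\otimes b\mapsto\psi(x)\otimes x'b\qquad(\psi\in X^\vee,\ x'\in X).
\]
We have $\la{XY}=X$ and $\la{YX^\vee}=X^\vee$. For a map as above $\theta\la f$ is $x\mapsto x'\psi(x)$, and $\theta\la{f^\sharp}$ is $\psi'\mapsto\psi'(x')\psi$. Both operators factor through $A$. In both cases composing the two factors in the opposite order gives the operator $b\mapsto\psi(x'b)$ on $A$. So the supertraces agree.
\end{proof}
\begin{lemmas}\label{pairing}
For a cell bimodule $X$ the formula
\[
\beta(x,\psi)=\str\bigl(A\r A,\ b\mapsto\psi(xb)\bigr)
\]
defines a perfect pairing of complexes $\la X\otimes\la{X^\vee}\r\CC$, which is natural in $X$.
\end{lemmas}
\begin{proof}
The formula descends to $\la X\otimes\la{X^\vee}$ by cyclicity of the supertrace, and naturality is clear. For $X=Ae\otimes e'A$ it is the evaluation pairing between $e'Ae$ and $(e'Ae)^*$. A cell bimodule is a sum of shifts of these if we forget the differential.
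\end{proof}

\subsection{A secondary trace}
Let $V$ be a finite dimensional complex whose cohomology is concentrated in degree zero, and let $\iota$ be a closed endomorphism of degree one. Then $\iota=[\partial,N]$ for some $N$, and $1-\delta N$ is an isomorphism of complexes $V\otimes D\r V_\iota$. So $H^0(V_\iota)$ is free over $D$.

A \emph{framing} of $V_\iota$ is a basis of $H^0(V_\iota)$. Its reduction modulo $\delta$ gives a ``constant'' basis of $H^0(V)\otimes D$. We call $N$ \emph{normalized} if $1-\delta N$ sends this constant basis to the framing. A normalized $N$ exists, and it is unique up to a null-homotopic chain map. Hence for every chain map $F:V\r V$ the number
\[
\sigma(F,\iota)=\str(FN)
\]
depends only on $F$, $\iota$ and the framing.
\begin{lemmas}\label{sigma}
\begin{enumerate}
\item If $h$ has degree $-1$ then $\sigma(F+[\partial,h],\iota)=\sigma(F,\iota)+\str(h\iota)$.
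\item Let $p+\delta w:V_\iota\r V'_{\iota'}$ be a chain map which respects the framings, and let $q:V'\r V$ be a chain map. Then
\[
\sigma(pq,\iota')=\sigma(qp,\iota)-\str(qw).
\]
\end{enumerate}
\end{lemmas}
\begin{proof}
For (1) we have $\str([\partial,h]N)=\str(h[\partial,N])$. For (2) choose normalized $N,N'$. The chain map
\[
(1+\delta N')(p+\delta w)(1-\delta N)=p+\delta(w+N'p-pN)
\]
from $V\otimes D$ to $V'\otimes D$ sends the constant basis to the constant basis. So $w+N'p-pN$ is null-homotopic. Compose with $q$ and take the supertrace.
\end{proof}

\subsection{Twisting the diagonal}\label{sec:twist}
We now place ourselves in the setting of Theorem \ref{euler}. By Lemma \ref{tate} the matrix $\Gamma(1)$ is invertible, and the classes of the $e_i$ form a basis of $\HH_*(B)$.

Let $D'=\CC\oplus\mathfrak n$ be a finite dimensional commutative algebra with $\mathfrak n^2=0$. An element $g\in1+\mathfrak n$ acts on $B\otimes D'$ by $g^w$ in weight $w$. Let $L_g$ be the bimodule $B\otimes D'$ with the right action twisted by $g$. There are isomorphisms
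\begin{equation}\label{law}
L_gL_h\cong L_{gh},\qquad x\otimes y\mapsto x\,g(y).
\end{equation}
Put $Z_i=Be_i\otimes e_iB$ and let $u_i(g):Z_i\otimes D'\r L_g$ be the bimodule map sending $e_i\otimes e_i$ to $e_i$. The image of $e_i\otimes e_i$ in the Hochschild homology $H^0\la{L_g}$ is denoted by $b_i(g)$. By Nakayama's lemma the $b_i(g)$ form a basis $b(g)$ of $H^*\la{L_g}$. All of this is compatible with change of $D'$.

By Proposition \ref{model}, $B$ is Morita equivalent to a finite dimensional DG-algebra $A$, with $Be_i$ corresponding to a summand $Ae_i$ of $A$, such that there is a surjective quasi-isomorphism $\epsilon:X\r A$ from a cell bimodule. We transport $L_g$, $u_i(g)$, $b(g)$ and \eqref{law} to the derived categories of bimodules over $A$. We do not need a weight grading on $A$.

As $L_{1+\delta}$ is a first order deformation of the diagonal, we may choose $\iota$ and an isomorphism $X_\iota\cong L_{1+\delta}$ which reduces to $\epsilon$. By base change $X_{-\iota}\cong L_{1-\delta}$. First order deformations of cell bimodules are homotopically projective, as one sees by applying $\Hom$ to the sequences $0\r\delta M\r M\r M/\delta M\r0$. So morphisms out of them in the derived category are represented by chain maps. In particular \eqref{law} is represented by a chain map
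\[
\mu:X_{-\iota}X_\iota\r A\otimes D .
\]
The $D$-linear version $(X_{-\iota})^\vee$ of the dual has the form $(X^\vee)_{\iota^\vee}$, and the adjoint of $\mu$ is a quasi-isomorphism $X_\iota\r(X^\vee)_{\iota^\vee}$. Thus $b(1+\delta)$ gives framings of both $\la X_\iota$ and $\la{X^\vee}_{\iota^\vee}$. Put
\[
\tau=\sigma(\id_{\la X},\iota),\qquad\tau^\vee=\sigma(\id_{\la{X^\vee}},\iota^\vee).
\]
\begin{lemmas}\label{gram}
One has $\det\Gamma(1-\delta)=\det\Gamma(1)\cdot\bigl(1+(\tau-\tau^\vee)\delta\bigr)$.
\end{lemmas}
\begin{proof}
Extend $\beta$ to a $D$-linear pairing between $\la{X_{-\iota}}$ and $\la{(X_{-\iota})^\vee}$. We claim that
\begin{equation}\label{cardy}
\beta\bigl(b_i(1-\delta),b_j(1+\delta)\bigr)=\Gamma_{ij}(1-\delta).
\end{equation}
The composition $\mu\circ(u_i(1-\delta)\otimes u_j(1+\delta))$ is a bimodule map
\[
Z_iZ_j\otimes D=Ae_i\otimes e_iAe_j\otimes e_jA\otimes D\r A\otimes D,
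\]
that is, an endomorphism $\nu$ of the complex $e_iAe_j\otimes D$. By naturality we may compute the left side of \eqref{cardy} with the pairing for $Z_i$, and the result is $\str\nu$. The effect of $\nu$ on cohomology is Morita invariant. Computing over $B$ we find that it is the action of $1-\delta$ on $H^*(e_iBe_j)\otimes D$. This proves \eqref{cardy}.

Let $N$ and $N^\vee$ be normalized for $\la X_\iota$ and $\la{X^\vee}_{\iota^\vee}$. Then $1+\delta N$ sends the constant basis to $b(1-\delta)$, and $1-\delta N^\vee$ sends it to $b(1+\delta)$. If $N^t$ is the transpose of $N^\vee$ with respect to $\beta$, then
\[
\beta\bigl((1+\delta N)x,(1-\delta N^\vee)\psi\bigr)=\beta\bigl((1+\delta(N-N^t))x,\psi\bigr).
\]
Here $N-N^t$ is a chain map, and its trace on cohomology is $\str N-\str N^\vee=\tau-\tau^\vee$. Taking determinants finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{euler}}\label{sec:proofeuler}
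By Lemma \ref{gram} we must show that $\tau=\tau^\vee$. We will compute the same two traces twice, using Lemma \ref{rotate}.

Let $Y$ be a second copy of $X$. Since $\epsilon$ is a surjective quasi-isomorphism there are chain maps $s_1:X\r YX$ and $s_2:Y\r YX$ with $(\epsilon\otimes1)s_1=\id$ and $(1\otimes\epsilon)s_2=\id$. Define $f_1,f_2:XY\r YX$ by
\[
f_1=s_1(1\otimes\epsilon),\qquad f_2=s_2(\epsilon\otimes1).
\]
Both have the same composition with the quasi-isomorphism $\epsilon\otimes\epsilon$, so $f_1-f_2=[\partial,h]$ for some $h$. For the same reason we may choose a chain map
\[
\varphi=f_1+\delta w:X_{-\iota}Y_\iota\r YX\otimes D
\]
such that $(\epsilon\otimes\epsilon)\varphi$ is homotopic to $\mu$. Put
\[
\kappa=\Tr\bigl(h\,(1\otimes\iota)\bigr).
\]
\begin{lemmas}\label{first}
One has $\Tr(w)=\kappa$.
\end{lemmas}
\begin{proof}
Put $V=\la{XY}$ and $F_i=\theta\la{f_i}$. Let $\iota_X,\iota_Y$ be the endomorphisms of $V$ induced by $\iota$ on the two factors. Using \eqref{law} we frame $V_{\iota_X}$ and $V_{\iota_Y}$ by $b(1+\delta)$, and $V_{\iota_Y-\iota_X}$ by $b(1)$.

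The map $p=\la{1\otimes\epsilon}:V_{\iota_X}\r\la X_\iota$ respects the framings. With $q=\theta\la{s_1}$ we have $qp=F_1$ and $pq=\la{(\epsilon\otimes1)s_1}=\id$. So Lemma \ref{sigma}(2) gives $\sigma(F_1,\iota_X)=\tau$. In the same way $\sigma(F_2,\iota_Y)=\tau$, and then Lemma \ref{sigma}(1) gives $\sigma(F_1,\iota_Y)=\tau+\kappa$.

Next we check that
\begin{equation}\label{additive}
\sigma(F_1,\iota_Y-\iota_X)=\sigma(F_1,\iota_Y)-\sigma(F_1,\iota_X).
\end{equation}
Over $D'=\CC[\delta_1,\delta_2]/(\delta_1,\delta_2)^2$ the differential $\partial+\delta_1\iota_X+\delta_2\iota_Y$ on $V\otimes D'$ computes $\la{L_{1+\delta_1+\delta_2}}$. Choose a trivialization $1-\delta_1N_1-\delta_2N_2$ which sends the constant basis to $b(1+\delta_1+\delta_2)$. Specialize $(\delta_1,\delta_2)$ to $(\delta,0)$, $(0,\delta)$ and $(-\delta,\delta)$. We find that $N_1$, $N_2$ and $N_2-N_1$ are normalized for $\iota_X$, $\iota_Y$ and $\iota_Y-\iota_X$, which proves \eqref{additive}.

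Finally, by the choice of $\varphi$, the map $\theta\la\varphi=F_1+\delta\,\theta\la w$ from $V_{\iota_Y-\iota_X}$ to $V\otimes D$ sends the framing to the constant basis. By Lemma \ref{sigma}(2) with $q=\id$ we obtain $\sigma(F_1,\iota_Y-\iota_X)=\Tr(w)$. Comparing with \eqref{additive} gives $\Tr(w)=(\tau+\kappa)-\tau$.
\end{proof}
\begin{lemmas}\label{second}
One has $\tau^\vee=\tau+\kappa-\Tr(w)$.
\end{lemmas}
\begin{proof}
Put $V'=\la{YX^\vee}$ and $F_i'=\theta\la{f_i^\sharp}$. It carries the endomorphisms $\iota_Y$ and $\iota^\vee$ coming from the two factors. Let $\epsilon^\vee:A\r X^\vee$ be the dual of $\epsilon$. We choose the framings so that they are respected by the quasi-isomorphisms
\[
\la{1\otimes\epsilon^\vee}:\la Y_\iota\r V'_{\iota_Y},\qquad
\la{\epsilon\otimes1}:V'_{\iota^\vee}\r\la{X^\vee}_{\iota^\vee}.
\]
View $s_1$ as a map $XA\r YX$ and $s_2$ as a map $AY\r YX$. Their mates are maps $s_1^\sharp:X^\vee\r X^\vee Y$ and $s_2^\sharp:YX^\vee\r Y$. By naturality
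\begin{align*}
f_1^\sharp&=s_1^\sharp(\epsilon\otimes1),&(1\otimes\epsilon)s_1^\sharp&=\id,\\
f_2^\sharp&=(\epsilon^\vee\otimes1)s_2^\sharp,&s_2^\sharp(1\otimes\epsilon^\vee)&=\id.
\end{align*}
Apply Lemma \ref{sigma}(2) with $(p,q)=(\la{\epsilon\otimes1},\theta\la{s_1^\sharp})$, and then with $(p,q)=(\la{1\otimes\epsilon^\vee},\la{s_2^\sharp})$. This yields
\[
\sigma(F_1',\iota^\vee)=\tau^\vee,\qquad\sigma(F_2',\iota_Y)=\tau .
\]
We have $f_1^\sharp-f_2^\sharp=[\partial,h^\sharp]$, and $h^\sharp(\iota\otimes1)$ is the mate of $h(1\otimes\iota)$. So Lemmas \ref{sigma}(1) and \ref{rotate} give $\sigma(F_1',\iota_Y)=\tau+\kappa$.

Now consider the mate of $\varphi$,
\[
\varphi^\sharp=f_1^\sharp+\delta w^\sharp:Y_\iota X^\vee\r(X^\vee)_{\iota^\vee}Y .
\]
The composition $(1\otimes\epsilon)\varphi^\sharp(1\otimes\epsilon^\vee)$ is the adjoint of $(\epsilon\otimes\epsilon)\varphi$. Hence it is homotopic to the adjoint of $\mu$, which is the map we used to frame $\la{X^\vee}_{\iota^\vee}$. Therefore $\theta\la{\varphi^\sharp}:V'_{\iota_Y}\r V'_{\iota^\vee}$ respects the framings. By Lemmas \ref{sigma}(2) and \ref{rotate},
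\[
\tau^\vee=\sigma(F_1',\iota^\vee)=\sigma(F_1',\iota_Y)-\Tr(w^\sharp)=\tau+\kappa-\Tr(w).\qedhere
\]
\end{proof}
Lemmas \ref{first} and \ref{second} give $\tau=\tau^\vee$, and Theorem \ref{euler} follows.

\section{Crepant resolutions of graded Gorenstein rings}
\subsection{Graded resolutions and their compactifications}\label{sec:graded}
Let $R=\CC+R_1+R_2+\cdots$ be a finitely generated graded normal Gorenstein domain of dimension $d$ with Gorenstein parameter $a$. For now its singularities need not be isolated. Let $M_1,\dots,M_n$ be graded reflexive modules whose completions are indecomposable and pairwise non-isomorphic. Put $\Lambda=\End_R(\bigoplus_iM_i)$, and assume that $\widehat\Lambda$ is an NCCR of $\widehat R$.

The grading of $\Lambda$ is bounded below. The quotient of $\Lambda$ by its graded radical is $\CC^n$, placed in degree zero. Let $e_1,\dots,e_n$ be the idempotents corresponding to the $M_i$. Every finitely generated graded module has a finite resolution by sums of shifts of the $\Lambda e_i$. Since $\Lambda$ is reflexive and is Azumaya in codimension one, the trace form gives an isomorphism of graded bimodules
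\begin{equation}\label{symmetric}
\Lambda\cong\Hom_R(\Lambda,R).
\end{equation}

The Grothendieck group of graded modules is free over $\ZZ[t^{\pm1}]$ on the $\Lambda e_i$, where $t$ acts by $?(-1)$. The classes of the simple modules form a square matrix $P(t)$. It is inverse to the matrix of Hilbert series of the $e_i\Lambda e_j$, so we may write
\[
\det P(t)=t^v\,p(t),\qquad p\in\ZZ[t],\quad p(0)\neq0 .
\]
As $K_0(\qgr\Lambda)$ is the cokernel of $P(t)$, its rank is $N=\deg p$.

We compactify by adjoining a central variable $x$ of degree one. We give $\Lambda[x]$ a second grading, the weight, which is the original grading on $\Lambda$ and for which $x$ has weight zero.
\begin{lemmas}\label{diagonal}
Let $\Sigma$ be $\Lambda$ or $\Lambda[x]$. If $G$ is the sum of a sufficiently large finite set of objects $\Sigma e_i(j)$, then $G$ generates $D^b(\qgr\Sigma)$ and $\RHom_{\qgr\Sigma}(G,G)$ is of Tate type.
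\end{lemmas}
\begin{proof}
Let $S$ be $R$ or $R[x]$ respectively, let $W$ be the complement of the vertex in $\Spec S$ and put $\Zscr=[W/\Gm]$. This is a proper Deligne-Mumford stack, and $\qgr\Sigma$ is the category of coherent modules over the coherent sheaf of algebras $\mathcal A$ defined by $\Sigma$. The $\Ext$-groups between the $\Sigma e_i(j)$ are cohomology groups of coherent sheaves on $\Zscr$. So they have finite total dimension.

The kernel of the identity functor is a coherent $\mathcal A\boxtimes\mathcal A^\circ$-module on $\Zscr\times\Zscr$. It is therefore the restriction to $W\times W$ of a finitely generated $\ZZ^2$-graded $\Sigma\otimes\Sigma^\circ$-module. The graded simple modules of $\Sigma\otimes\Sigma^\circ$ are tensor products of simple modules, so they have finite projective dimension. Hence our module has a finite resolution by finite sums of modules $\Sigma e_i(j)\otimes e_k\Sigma(l)$. The functor with such a kernel is
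\[
F\mapsto\Sigma e_i(j)\otimes\RHom_{\qgr\Sigma}(\Sigma e_k(-l),F).
\]
It suffices to include in $G$ all the $\Sigma e_i(j)$ and $\Sigma e_k(-l)$ which occur.
\end{proof}

\subsection{Counting the summands}
\begin{propositions}\label{count}
With the notations of \S\ref{sec:graded} one has
\[
an=\rk K_0(\qgr\Lambda).
\]
\end{propositions}
\begin{proof}
Let $K$ be the Grothendieck group of bigraded $\Lambda[x]$-modules modulo those of finite length. It is a module over $\ZZ[s^{\pm1},z^{\pm1}]$, where $s$ and $z$ raise the degree and the weight by one. Using the Koszul complex of $x$ we see that $K$ is the cokernel of $(1-s)P(sz)$. Similarly $K_0(\qgr\Lambda[x])$ is the cokernel of $(1-s)P(s)$, which has rank $r=n+N$.

Put $K'=K\otimes_{\ZZ[z^{\pm1}]}\QQ(z)$. The characteristic polynomial of $s$ on $K'$ is a scalar multiple of $(1-s)^np(sz)$. So $K'$ has dimension $r$, and the determinant of $s$ on it is a non-zero constant times $z^{-N}$.

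For bigraded modules $F,F'$ put
\[
\chi_z(F,F')=\sum_{q,w}(-1)^q\dim\Ext^q_{\qgr\Lambda[x]}(F,F')_w\,z^w.
\]
The canonical module of $R[x]$ is free on a generator of degree $a+1$ and weight $a$. Since $\Lambda[x]$ is maximal Cohen-Macaulay, \eqref{symmetric} and graded local duality give
\begin{equation}\label{serre}
\chi_z(F,F')=\chi_{1/z}(F',\mathsf SF),\qquad \mathsf S=(-1)^ds^{a+1}z^a ,
\end{equation}
first for projective modules and hence on all of $K$. The determinant of $\mathsf S$ on $K'$ is a non-zero constant times
\[
z^{a(n+N)-(a+1)N}=z^{an-N}.
\]

Choose objects $G_1,\dots,G_r$ among the $\Lambda[x]e_i(j)$ which form a basis of $K_0(\qgr\Lambda[x])_\QQ$, and include them in the generator $G$ of Lemma \ref{diagonal}. Compute $\RHom(G,G)$ by the \v Cech complex of a system of bihomogeneous parameters of $R[x]$. This gives a DG-algebra of Tate type with a weight grading. So Theorem \ref{euler} applies to
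\[
\gamma(z)=\det\bigl(\chi_z(G_i,G_j)\bigr)_{i,j},
\]
and we have $\gamma(1)\neq0$ and $\gamma'(1)=0$. In particular the $G_i$ form a basis of $K'$. Taking determinants in \eqref{serre} we obtain
\[
\gamma(z)=c\,z^{N-an}\,\gamma(1/z)
\]
for a non-zero constant $c$. The logarithmic derivative at $z=1$ is $2\gamma'(1)/\gamma(1)=N-an$. Hence $N=an$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:proofmain}
We need the following result \cite[Prop.\ 7.1]{KMV} (in the numbering of the arXiv version): a finitely generated $\widehat R$-module $M$ with $\Ext^1_{\widehat R}(M,M)=0$ is the completion of a finitely generated graded $R$-module.

Let $\End_{\widehat R}(M)$ be an NCCR. By Morita equivalence we may assume that the indecomposable summands of $M$ are pairwise non-isomorphic. At a non-maximal prime the ring $\widehat R$ is regular and $\End(M)$ is free, so $M$ is free there by \cite[Thm 4.4]{AG}. Thus $\Ext^1(M,M)$ has finite length. Since $M$ is reflexive and $\End(M)$ has depth at least three, the depth lemma shows that $\Ext^1(M,M)=0$. So every indecomposable summand of $M$ is gradable. We are now in the setting of \S\ref{sec:graded}, and we use its notations.

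The module $\bigoplus_iM_i$ defines a non-zero vector bundle on the smooth proper stack $\Xscr=[U/\Gm]$. Hence $\qgr\Lambda\cong\coh(\Xscr)$, and Proposition \ref{count} gives $an=\rk K_0(\Xscr)$. In particular $a>0$.

By Lemmas \ref{diagonal} and \ref{tate}, $\HH_*(\Xscr)$ is concentrated in degree zero and equals $K_0(\Xscr)\otimes\CC$. So the same holds for periodic cyclic homology, viewed as a $\ZZ/2$-graded space. The latter is the Betti cohomology of the inertia stack \cite{HLP}, and the inertia stack is the disjoint union of the $[U^\zeta/\Gm]$. Therefore
\[
an=\sum_{\zeta\in\CC^*}\chi(U^\zeta/\Gm).
\]

It remains to recognize the stringy Euler number. The weighted blowup $[(U\times\mathbb A^1)/\Gm]\r\Spec R$, with weight $-1$ on $\mathbb A^1$, is a resolution by a smooth Deligne-Mumford stack. Its exceptional divisor is $\Xscr$, with discrepancy $a-1\geq0$. By the McKay correspondence for log terminal pairs \cite{Batyrev,Yasuda}, $e_{\st}$ is the Euler characteristic of the inertia stack of this resolution, where the part lying over $\Xscr$ is counted with the factor $1/a$. The remaining part is $U$, which has Euler characteristic zero. So $e_{\st}=\frac1a\sum_\zeta\chi(U^\zeta/\Gm)=n$. \qed

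\section{The two examples (again)}\label{sec:examples}
An NCCR of $R$ gives one of $\widehat R$ by completion. In both examples $R$ is generated in degree one. So by Theorem \ref{main} an NCCR can exist only if $a$ divides $\chi(\Proj R)$.

\subsection{Example \ref{ex1}}
Here $a=m$ and $\chi(\Proj R)=\binom mp$, which proves the first assertion of Corollary \ref{cor}. Assume that $p$ is prime. If $p\mid m$ then
\[
\frac1m\binom mp=\frac1p\binom{m-1}{p-1},\qquad\binom{m-1}{p-1}\equiv(-1)^{p-1}\pmod p ,
\]
so there is no NCCR. If $p\nmid m$ then an NCCR exists by \cite{SV,Doyle}.

\subsection{Example \ref{ex2}}
Let $h^\vee$ be the dual Coxeter number. The minimal orbit has dimension $2h^\vee-2$ and its symplectic form has degree one, so $a=h^\vee-1$. The Euler characteristic of $\Proj R$ is the number of long roots. For $D_m$, $E_6$, $E_7$ and $E_8$ the stringy Euler numbers are therefore
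\[
\frac{2m(m-1)}{2m-3},\qquad\frac{72}{11},\qquad\frac{126}{17},\qquad\frac{240}{29}.
\]
As $4m(m-1)=(2m-3)(2m+1)+3$, the first is not an integer for $m\ge4$. Neither are the other three. This completes the proof of Corollary \ref{cor}.

\section{A remark on Cartan determinants}\label{sec:cartan}
The Cartan determinant conjecture predicts that a finite dimensional algebra of finite global dimension has Cartan determinant $1$ \cite{Zacharia}. If the algebra is $\ZZ$-graded then its graded Cartan determinant is a unit of $\ZZ[z^{\pm1}]$. For non-negative gradings it is plainly constant, and this is used in \cite{Wilson}. Theorem \ref{euler} removes the positivity hypothesis.
\begin{proposition}
Let $A$ be a basic finite dimensional $\CC$-algebra of finite global dimension with an arbitrary $\ZZ$-grading. Then the determinant of its graded Cartan matrix $C(z)$ does not depend on $z$. If $q$ is even, then the skew group algebra $A\rtimes\mu_q$ defined by the grading has Cartan determinant $1$.
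\end{proposition}
\begin{proof}
The minimal bimodule resolution shows that $A$ is of Tate type. Graded projective resolutions of the simple modules give an inverse of $C(z)$ over $\ZZ[z^{\pm1}]$, so $\det C(z)=\pm z^v$. By Theorem \ref{euler} we have $v=0$. The Cartan matrix of $A\rtimes\mu_q$ is block circulant, with determinant $\prod_{\zeta^q=1}\det C(\zeta)=(\pm1)^q$.
\end{proof}

\appendix
\section{DG-algebras of Tate type}
We collect the two facts that were used above. The first is standard.
\begin{lemma}\label{tate}
If $B$ is of Tate type then $K_0(B)_\QQ$ is finite dimensional, its Euler form is non-degenerate, and the Chern character $K_0(B)\otimes\CC\r\HH_*(B)$ is an isomorphism.
\end{lemma}
\begin{proof}
Write the class of the diagonal as a finite sum $\sum_j\pm[M_j\otimes M_j']$. The action of a perfect bimodule on $K_0(B)$ and on $\HH_*(B)$ depends additively on its class, and the action of $M_j\otimes M_j'$ factors through the corresponding invariant of $\CC$. So every $y\in K_0(B)$ satisfies
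\[
y=\sum_j\pm\chi(M_j'\otimes^L_By)\,[M_j],
\]
which proves the first two assertions. Likewise $\HH_*(B)$ is spanned by the Chern characters of the $M_j$. The Chern character is injective because the Euler form factors through it, by the Riemann-Roch theorem of \cite{Shklyarov}.
\end{proof}
For the second we use a theorem of Efimov \cite{Efimov}. Let $\mathcal C$ be a smooth and proper DG-category over a field, and suppose that the class of its diagonal bimodule lies in the image of
\[
K_0(\mathcal C)\otimes K_0(\mathcal C^\circ)\r K_0(\mathcal C\otimes\mathcal C^\circ).
\]
Then the perfect $\mathcal C$-modules embed fully faithfully, at the DG-level, into a proper pretriangulated DG-category with a full exceptional collection.
\begin{proposition}\label{model}
Let $B$ be of Tate type and let $G_1,\dots,G_r$ be perfect $B$-modules. Then $B$ is Morita equivalent to a finite dimensional DG-algebra $A$ in such a way that each $G_i$ corresponds to a summand $Ae_i$ of $A$, and there is a surjective quasi-isomorphism from a cell bimodule to $A$.
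\end{proposition}
\begin{proof}
A proper DG-category with a full exceptional collection is Morita equivalent to a finite dimensional triangular DG-algebra $T$, and all its objects are represented by finite twisted complexes over $T$. This follows by induction, since adding an exceptional object amounts to forming the one-point extension by a finite twisted complex.

Write the diagonal of $B$ as an iterated cone of bimodules $M_j\otimes M_j'$. Let $G$ be the sum of $B$, the $G_i$, the $M_j$ and the $B$-duals of the $M'_j$. By Efimov's theorem we may represent each of these summands by a finite twisted complex over some $T$ as above. Let $A$ be the endomorphism DG-algebra of their sum, or its opposite according to conventions. It is finite dimensional and Morita equivalent to $B$, and the summands of $G$ give closed idempotents in it.

Each $M_j\otimes M_j'$ corresponds to a bimodule $Ae\otimes e'A$. So there is a quasi-isomorphism from a cell bimodule to $A$. To make it surjective, add the contractible free bimodule on generators $y$ and $\partial y$, with $y$ of degree zero, and send $y$ to $1$.
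\end{proof}

\end{document}
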